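\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Hcal}{\mathscr{H}}
\newcommand{\Ocal}{\mathscr{O}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\gfrak}{\mathfrak{g}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Orth}{\mathrm{O}}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\codim}{codim}
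\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title{Hypersurfaces with small Galois image}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} Let $X$ be a smooth hypersurface over $\Q$ of even dimension $n$ and degree $d$. By Hilbert's irreducibility theorem, the Galois action on the primitive $\ell$-adic cohomology of $X$ usually has open image in the orthogonal group. We determine how often this fails when $d$ is large in terms of $n$. We give an asymptotic formula for the number of exceptions of bounded height, and we show that almost all of them contain a linear space of dimension $n/2$ defined over $\Q$. This solves, in that range, the analogue for hypersurfaces of van der Waerden's problem on Galois groups of polynomials. As a consequence, the Tate conjecture holds for almost all of those hypersurfaces that carry a non-zero primitive Tate class.
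\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Throughout, $n=2m\ge 2$ is an even integer, $\ell$ is a prime, and $\Qbar$ is the algebraic closure of $\Q$ in $\C$.

\subsection{Galois groups of polynomials}

Consider the monic integer polynomials of degree $d$ with coefficients at most $B$ in absolute value. Almost all of them have the symmetric group as Galois group. The obvious exceptions are those with an integer root, and there are $\gg B^{d-1}$ of these. Van der Waerden \cite{vdW} predicted that for $d\ge 3$ this is the true order of magnitude of the exceptional set, and Bhargava \cite{BhargavaVdW} proved it.

A polynomial defines a hypersurface of dimension $0$, and its Galois group is the image of the Galois action on the cohomology of this hypersurface. So the problem makes sense in every dimension.

\subsection{Galois representations of hypersurfaces}

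Let $d\ge 4$ and $N=n+2$. The forms of degree $d$ in $N$ variables make up an affine space $\A^M$, where
$$
M=\binom{d+n+1}{n+1}.
$$
Let $U\subseteq \A^M$ be the open set of \emph{smooth} forms $f$, meaning that the hypersurface $X_f\subseteq\Pro^{n+1}$ is smooth. We write $\|f\|$ for the largest absolute value of a coefficient of $f$. For $f\in U(\Q)$, the absolute Galois group of $\Q$ acts on the lattice
$$
\Hcal_f=H^n_{\prim}(X_{f,\Qbar},\Z_\ell(m))
$$
and preserves the cup product. Its image is a closed subgroup $G_f$ of the orthogonal group $\Orth(\Hcal_f)$.

\begin{definition} For $1\le I\le \infty$, let $E(I,B)$ be the number of smooth forms $f\in\Z^M$ with $\|f\|\le B$ and $[\Orth(\Hcal_f):G_f]\ge I$.
\end{definition}

Thus $E(\infty,B)$ counts the hypersurfaces whose Galois image is not open. These include the hypersurfaces with a non-trivial primitive algebraic class or Tate class, and those whose Galois representation is reducible.

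\begin{question}\label{QMain} What is the true size of $E(\infty,B)$, and what does a typical exception look like?
\end{question}

The family of all hypersurfaces has large monodromy \cite[\S 4.4]{DeligneWeil}. It follows by arguments of Terasoma \cite{Terasoma} and Serre \cite[\S 10.6]{Serre} that the exceptions form a thin set, and the large sieve then gives $E(\infty,B)\ll B^{M-1/2}\log B$, see Cohen \cite{Cohen}. The theorem of Castillo and Dietmann \cite{CD}, applied to subgroups of large index, improves this to $E(\infty,B)\ll_\epsilon B^{M-1+\epsilon}$. We know of no better bound in the literature. A thin set can contain a hyperplane, so no general estimate for thin sets can save more than one power of $B$.

In the other direction, let us call a linear subspace of $\Pro^{n+1}$ of dimension $m$ an \emph{$m$-plane}. If $X_f$ contains an $m$-plane then $G_f$ is not open. Containing a given $m$-plane imposes
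$$
r=\binom{d+m}{m}
$$
linear conditions on $f$, so $E(\infty,B)\gg B^{M-r}$.

\subsection{The main result}

We answer Question \ref{QMain} in every even dimension, provided that the degree is large.

\begin{theorem}[The number of exceptions]\label{ThmMain} There is $d_0=d_0(n)$ such that the following holds for all $d\ge d_0$. There are constants $\gamma=\gamma(n,d)>0$ and $I_0=I_0(n,d,\ell)$ such that for $I_0\le I\le\infty$ we have
$$
E(I,B)=\gamma B^{M-r}+O(B^{M-r-1}).
$$
For all but $O(B^{M-r-1})$ of the forms counted, $X_f$ contains exactly one $m$-plane, and this plane is defined over $\Q$. The implicit constants depend only on $n$, $d$, and $\ell$.
\end{theorem}

The constant $\gamma$ is the explicit series \eqref{EqGamma}. For surfaces in $\Pro^3$, the proportion of exceptions has order $B^{-d-1}$. For fourfolds in $\Pro^5$ it has order $B^{-(d+1)(d+2)/2}$.

\subsection{The Tate conjecture}

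A \emph{Tate class} on $X_f$ is an element of $H^n(X_{f,\Qbar},\Q_\ell(m))$ with finite Galois orbit. The Tate conjecture predicts that these classes are spanned by algebraic cycles. It holds for almost all hypersurfaces for the vacuous reason that they have no non-zero primitive Tate class. We show that it still holds almost always after the vacuous cases are discarded.

\begin{theorem}[Tate classes are usually algebraic]\label{ThmTate} Let $d\ge d_0(n)$ and consider the smooth forms $f\in \Z^M$ with $\|f\|\le B$.
\begin{itemize}
\item[(i)] The number of them for which $X_f$ has a non-zero primitive Tate class is $\gamma B^{M-r}+O(B^{M-r-1})$.
\item[(ii)] For all but $O_\epsilon(B^{M-r-1+\epsilon})$ of them, the Galois representation $H^n(X_{f,\Qbar},\Q_\ell(m))$ is semisimple and satisfies the Tate conjecture.
\end{itemize}
\end{theorem}

\subsection{Structure of the paper}

In Section \ref{SecEtale} we show that the forms with small Galois image lie on $O(B^\epsilon)$ subvarieties with small geometric monodromy. We do this by applying the determinant method on \'etale covers of large degree. This idea is due to Ellenberg--Venkatesh \cite{EV}, and the induction on the dimension is that of Ellenberg--Lawrence--Venkatesh \cite{ELV}; see also \cite{BM,Chiu,Mem}. The covers that we use are attached to subgroups of an $\ell$-adic group, as in the uniform open image theorem of Cadoret--Tamagawa \cite{CT} for families over curves.

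In Sections \ref{SecJac} and \ref{SecMono} we prove that the monodromy of a family of small codimension can only drop because of Hodge classes. A theorem of Otwinowska \cite{Otw}, which extends work of Green \cite{Green} and Voisin \cite{Voisin} on surfaces, then provides an $m$-plane.

In Section \ref{SecPlanes} we count the hypersurfaces that contain an $m$-plane. The difficulty there is that the plane can have much larger height than the hypersurface. Finally, in Section \ref{SecProofs} we deduce Theorems \ref{ThmMain} and \ref{ThmTate}.

\subsection{Some final questions}

Our arguments need $d$ to be large, and we have not computed $d_0(n)$. So the following case remains open.

\begin{question} Does the conclusion of Theorem \ref{ThmMain} hold for quartic surfaces?
\end{question}

We also say nothing about odd dimension, where linear spaces do not contribute to the middle cohomology.

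\begin{question} In odd dimension, what does a typical hypersurface with non-open Galois image look like?
\end{question}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{\'Etale covers}\label{SecEtale}

In this section we reduce the counting problem to a question about monodromy. Subvarieties are closed, irreducible, and defined over $\Qbar$. We use freely that a subvariety of $\A^M$ of dimension $s$ and degree at most $D$ has $O_{M,D}(B^s)$ integral points of size at most $B$.

The lattices $\Hcal_f$ are the fibres of a $\Z_\ell$-local system on $U$, of rank $h$, say. Choosing a basis gives a homomorphism $\pi_1(U)\to\GL_h(\Z_\ell)$, and we view $G_f$ as a subgroup of $\GL_h(\Z_\ell)$ up to conjugacy. For a subvariety $V\subseteq \A^M$ meeting $U$, let $V^\circ$ be the smooth locus of $V\cap U$. Let $\Gamma_V\subseteq\GL_h(\Z_\ell)$ be the image of the geometric fundamental group of $V^\circ$, again up to conjugacy. It is the closure of the image of $\pi_1(V^\circ(\C))$.

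We first need to measure the dimension of an $\ell$-adic group at a finite level. For a closed subgroup $C\subseteq \GL_h(\Z_\ell)$, let $C(k)$ be the kernel of reduction modulo $\ell^k$ on $C$. For $k\ge 2$ put
$$
\delta_k(C)=\dim_{\F_\ell} C(k)/C(k+1).
$$
This number depends only on the conjugacy class of $C$. The next lemma is standard.

\begin{lemma}[Dimension at finite level]\label{LemmaDelta} Let $C\subseteq C'$ be closed subgroups of $\GL_h(\Z_\ell)$.
\begin{itemize}
\item[(i)] The sequence $\delta_k(C)$ is non-decreasing, and it equals $\dim C$ for large $k$.
\item[(ii)] If $\delta_k(C)\ge \dim C'$, then $[C':C]\le \ell^{kh^2}$.
\end{itemize}
\end{lemma}
\begin{proof} For $k\ge 2$ we have $(1+\ell^kA)^\ell\equiv 1+\ell^{k+1}A \bmod \ell^{k+2}$. Hence the $\ell$-th power map injects $C(k)/C(k+1)$ into $C(k+1)/C(k+2)$. For large $k$, the logarithm identifies $C(k)$ with $\ell^k(\mathrm{Lie}(C)\cap M_h(\Z_\ell))$. This proves (i).

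In (ii), item (i) gives $\delta_j(C)=\delta_j(C')$ for all $j\ge k$. As $C$ is closed, it contains $C'(k)$.
\end{proof}

We also need the following uniformity statement, of the kind used in \cite{ELV}.

\begin{lemma}[Monodromy in bounded degree]\label{LemmaFinite} As $V$ varies over the subvarieties of degree at most $D$ that meet $U$, the groups $\Gamma_V$ lie in finitely many conjugacy classes.
\end{lemma}
\begin{proof} The projective closures of these $V$ have finitely many Hilbert polynomials, see \cite[\S 2]{ELV}. So the $V^\circ$ are fibres of a single quasi-projective family mapping to $U$, namely an open part of the universal family over a finite union of Hilbert schemes. By Hardt's theorem \cite{Hardt}, the complex points of the base split into finitely many connected semi-algebraic sets, over each of which the family is topologically trivial. Over one such set the maps $V^\circ(\C)\to U(\C)$ are homotopic, so their images on fundamental groups are conjugate.
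\end{proof}

The Diophantine input is Broberg's form \cite{Broberg} of Heath-Brown's determinant method \cite{HB}. See \cite[\S 2]{ELV} for this formulation.

\begin{theorem}[Broberg]\label{ThmBroberg} Let $W\subseteq \Pro^{M'}$ be a subvariety defined over $\Q$, of dimension $s\ge 1$ and degree $\Delta$. Its rational points of height at most $B$ lie on $O(B^{(s+2)/\Delta^{1/s}})$ hypersurfaces of degree $O(1)$, none of which contains $W$. The implicit constants depend only on $M'$ and $\Delta$.
\end{theorem}

Here is the inductive step.

\begin{proposition}[Lowering the dimension]\label{PropStep} Let $D,e\ge 1$ and $\epsilon>0$. There are integers $k\ge 2$ and $D'$ with the following property. Let $V\subseteq\A^M$ be a subvariety meeting $U$, with $\deg V\le D$ and $\dim\Gamma_V\ge e$. Then the smooth forms $f\in V\cap\Z^M$ with
$$
\|f\|\le B\quad\mbox{ and }\quad \delta_k(G_f)<e
$$
lie on $O(B^\epsilon)$ proper subvarieties of $V$ of degree at most $D'$. The implicit constant is independent of $V$ and $B$.
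\end{proposition}
\begin{proof} By Lemmas \ref{LemmaDelta} and \ref{LemmaFinite}, there is $k_0\ge 2$ such that $\delta_{k_0}(\Gamma_V)\ge e$ for all the $V$ in question. Choose $k\ge k_0$ so large that $\Omega=\ell^{k+1-k_0-k_0h^2}$ satisfies $\Omega\ge 1$ and $(M+2)/\Omega^{1/M}\le\epsilon$. Let a bar denote the image in $\overline{G}=\GL_h(\Z/\ell^{k+1})$. If $C$ is a closed subgroup with $\delta_k(C)<e$, then Lemma \ref{LemmaDelta} gives
$$
\#\overline{\Gamma}_V\ge \ell^{e(k+1-k_0)}\quad\mbox{ and }\quad \#\overline{C}\le \ell^{k_0h^2+(e-1)(k+1-k_0)}.
$$
So every orbit of $\Gamma_V$ on $\overline{G}/\overline{C}$ has at least $\Omega$ elements.

Take the disjoint union of the $\pi_1(U)$-sets $\overline{G}/\overline{C}$ over the finitely many possible $\overline{C}$. It defines a finite \'etale cover of $U$ over $\Q$. Let $\pi:Y\to\Pro^M$ be the normalization of $\Pro^M$ in this cover. Choose $a\ge 1$ such that $\pi^*\Ocal(a)$ is very ample, and use it to embed $Y$ in some $\Pro^{M'}$. None of these choices depends on $V$.

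Let $f$ be as in the statement. Then $G_f$ fixes a point of $\overline{G}/\overline{G}_f$, so $f$ lifts to a point of $Y(\Q)$. This point has height $O(B^a)$.

The singular locus of $V$ lies on a hypersurface of bounded degree that does not contain $V$, so we may assume $f\in V^\circ$. Note that $s=\dim V\ge 1$ because $e\ge 1$. The connected components of $\pi^{-1}(V^\circ)$ correspond to the orbits of $\Gamma_V$. There are boundedly many of them, and the closure $W\subseteq\Pro^{M'}$ of each one satisfies
$$
a^s\Omega\le \deg W\le a^s D\deg\pi.
$$
If $W$ is not defined over $\Q$, its rational points lie on its intersection with a different Galois conjugate. Otherwise Theorem \ref{ThmBroberg} applies, and the exponent of $B$ that it gives is
$$
\frac{a(s+2)}{(\deg W)^{1/s}}\le\frac{s+2}{\Omega^{1/s}}\le\epsilon.
$$
In both cases, B\'ezout's theorem shows that the lifts in $W$ lie on $O(B^\epsilon)$ subvarieties of $W$ of dimension less than $s$ and of bounded degree. Their images under $\pi$ are the required subvarieties of $V$.
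\end{proof}

\begin{corollary}[Covering the exceptions]\label{CoroCover} Let $e\ge 1$ and $\epsilon>0$. There is $k\ge 2$ such that the smooth forms $f\in\Z^M$ with $\|f\|\le B$ and $\delta_k(G_f)<e$ lie on $O(B^\epsilon)$ subvarieties $V$ of degree $O(1)$, each meeting $U$ and having $\dim\Gamma_V<e$.
\end{corollary}
\begin{proof} Start with $V=\A^M$. At each stage, keep the subvarieties with $\dim \Gamma_V<e$ and apply Proposition \ref{PropStep}, with $\epsilon/M$ in place of $\epsilon$, to the others. Discard any subvariety that does not meet $U$. Points have trivial monodromy, so the process ends after at most $M$ stages. By Lemma \ref{LemmaDelta}(i), the largest of the integers $k$ used works for all the stages.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Multiplication in Jacobian rings}\label{SecJac}

In this section we collect the algebra needed to compute monodromy groups. Here and in Section \ref{SecMono}, implicit constants depend only on $n$, and $d$ is large in terms of $n$.

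Let $S=\C[x_1,\dots,x_N]=\bigoplus_a S_a$. Fix a smooth form $f\in S_d$, let $J$ be the ideal generated by its partial derivatives, and let $R=S/J$. The partial derivatives form a regular sequence. By Macaulay's theorem, the top degree of $R$ is $\sigma=N(d-2)$, and the multiplication pairings $R_a\times R_{\sigma-a}\to R_\sigma\simeq\C$ are perfect. We put
$$
a_q=(q+1)d-N\quad\mbox{ and }\quad H=\bigoplus_{q=0}^n R_{a_q}.
$$
Then $a_q+a_{n-q}=\sigma$ and $\dim H\asymp d^{n+1}$. The space $S_d$ acts on $H$ by multiplication. As $N\ge 4$, we have $R_a=S_a$ for $a\le a_0+1$.

For a subspace $W\subseteq S_a$ we write $c(W)=\codim (W)/\dim S_a$.

\begin{lemma}[Products of subspaces]\label{LemmaProducts} For subspaces $W\subseteq S_a$ and $W'\subseteq S_b$ we have $c(WW')\le c(W)+c(W')$.
\end{lemma}
\begin{proof} Choose a random pair of monomials $x^\alpha\in S_a$ and $x^\beta\in S_b$, with probability proportional to $\prod_i\binom{\alpha_i+\beta_i}{\alpha_i}$. The sum of these weights is $\binom{a+b+N-1}{b}$ when $\alpha$ is fixed, $\binom{a+b+N-1}{a}$ when $\beta$ is fixed, and $\binom{a+b}{a}$ when $\alpha+\beta$ is fixed. So each of $x^\alpha$, $x^\beta$, $x^{\alpha+\beta}$ is uniformly distributed among the monomials of its degree.

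Fix a monomial order. If $x^{\alpha+\beta}$ is not the leading monomial of an element of $WW'$, then $x^\alpha$ is not one for $W$, or $x^\beta$ is not one for $W'$. These three events have probabilities $c(WW')$, $c(W)$, and $c(W')$.
\end{proof}

The next proof compares Hilbert functions with base loci, in the manner of Otwinowska \cite{Otw,OtwHodge}.

\begin{lemma}[Ranks of multiplication maps]\label{LemmaRank} Let $1\le j\le n$ and let $0\ne\omega\in R_a$, where $\sigma-a\ge (j+1)d-N-1$. Then $\dim (S_b\,\omega)\gg d^j$ for $b\in\{d-1,d\}$.
\end{lemma}
\begin{proof} Let $\mathfrak{a}\subseteq S$ be the annihilator of $\omega$. Put $s=\sigma-a$ and $\phi(t)=\dim (S/\mathfrak{a})_t=\dim (S_t\,\omega)$. By Macaulay's theorem, $\phi(t)=\phi(s-t)$ and $\phi(s)=1$.

Let $t=\lfloor d/(2N)\rfloor$. Suppose that the zero set of $\mathfrak{a}_t$ in $\C^N$ has dimension at most $j$. Then $N-j$ general elements of $\mathfrak{a}_t$ and $j$ general elements of $J_{d-1}$ form a regular sequence contained in $\mathfrak{a}$. This forces
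$$
s\le (N-j)(t-1)+j(d-2)\le (j+1/2)d,
$$
which is false for large $d$. So the zero set has a dominant linear projection to $\C^{j+1}$. It follows that $\phi(s-t)=\phi(t)\ge\binom{t+j}{j}\gg d^j$.

Finally, $b\le s-t$ and $\mathfrak{a}_{s-t}\supseteq \mathfrak{a}_bS_{s-t-b}$. Lemma \ref{LemmaProducts} then gives
$$
\phi(b)\ge \phi(s-t)\cdot\frac{\dim S_b}{\dim S_{s-t}}\gg d^j.\qedhere
$$
\end{proof}

The following is a variant of Donagi's symmetrizer argument \cite{Donagi} in which only a subspace of $S_d$ is allowed to act.

\begin{lemma}[No large splittings]\label{LemmaSplit} Let $T\subseteq S_d$ be a subspace of codimension at most $d^{m+1/2}$. Let $H=H'\oplus H''$, where $H'$ and $H''$ are graded and stable under $T$, and suppose that $H'\cap R_{a_0}\ne 0$. Then $\dim H''\ll d^{m+1/2}$.
\end{lemma}
\begin{proof} Write $S_{a_0}=R_{a_0}=W'\oplus W''$ according to the decomposition. We claim that $S_1W'\cap S_1W''=0$. Let
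$$
T_1=\{g\in S_{d-1} : x_ig\in T\mbox{ for all } i\},
$$
which has codimension at most $Nd^{m+1/2}$. If $u\in S_1W'\cap S_1W''$, then $T_1u\subseteq H'\cap H''=0$ in $R$. Hence $\dim (S_{d-1}u)\le Nd^{m+1/2}$. Since $n\ge m+1$, Lemma \ref{LemmaRank} with $j=n$ shows that $u=0$ in $R_{a_0+1}=S_{a_0+1}$. This proves the claim.

Thus $S_{a_0+1}=S_1W'\oplus S_1W''$. The projectors $p$ of $S_{a_0}$ onto $W'$ and $p^+$ of $S_{a_0+1}$ onto $S_1W'$ satisfy $p^+(x_iw)=x_ip(w)$ for all $i$ and $w$.

Any pair of endomorphisms $p$ of $S_a$ and $p^+$ of $S_{a+1}$ with this property consists of scalars. This is clear for $a=0$. For $a\ge 1$ and $v\in S_{a-1}$, we have $x_1p(x_iv)=x_ip(x_1v)$ for all $i$. So there is an endomorphism $p^-$ of $S_{a-1}$ with $p(x_iv)=x_ip^-(v)$, and we conclude by induction.

As $W'\ne 0$ we get $W'=S_{a_0}$. So $H'$ contains the image of $T^qS_{a_0}$ for each $q\le n$. By Lemma \ref{LemmaProducts}, the space $T^qS_{a_0}$ has codimension $O(d^{m+1/2})$ in $S_{a_q}$.
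\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Monodromy in small codimension}\label{SecMono}

In this section we determine which subvarieties of codimension at most $r+1$ have small monodromy.

Let $V\subseteq\A^M$ be a subvariety meeting $U$, and let $f\in V^\circ(\C)$. Let $\gfrak_V$ be the Lie algebra of the Zariski closure of the monodromy group of $V^\circ(\C)$ on $H^n_\prim(X_f,\Q)$, and put $\gfrak=\gfrak_V\otimes\C$. By a theorem of Deligne \cite[4.2.9]{DeligneHodge}, $\gfrak$ is semisimple. The algebraic hull of $\mathrm{Lie}(\Gamma_V)$ is $\gfrak_V\otimes\Q_\ell$, and a Lie algebra contains the derived algebra of its algebraic hull \cite[7.9]{Borel}. Therefore
\begin{equation}\label{EqDim}
\dim\Gamma_V=\dim\gfrak_V.
\end{equation}

By Griffiths \cite{Griffiths} we can identify $H^{n-q,q}_\prim(X_f)$ with $R_{a_q}$, and so $H^n_\prim(X_f,\C)$ with $H$. This can be done in such a way that the derivative $\theta(g)$ of the Hodge filtration in the direction $g\in S_d$ is multiplication by $g$. Let $\xi\in\so(H)$ act on $R_{a_q}$ by $m-q$, and let $T\subseteq S_d$ be the tangent space of $V$ at $f$. The following fact is well known.

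\begin{lemma}\label{LemmaFixed} We have $\theta(T)\subseteq\gfrak$ and $[\xi,\gfrak]\subseteq \gfrak$.
\end{lemma}
\begin{proof} Since $\gfrak$ is semisimple and preserves the cup product, it is the full annihilator of its invariants in the tensor powers of $H$. By the theorem of the fixed part \cite[4.1.2]{DeligneHodge}, these invariants form constant sub-variations of Hodge structure on a finite \'etale cover of $V^\circ$. So they are killed by $\theta(T)$, and the spaces that they form are stable under $\xi$.
\end{proof}

We will recognize $\gfrak$ from the size of a highest weight orbit. By a \emph{standard} representation we mean the defining representation of $\mathfrak{sl}$, $\so$, or $\mathfrak{sp}$, or its dual.

\begin{lemma}[Highest weight orbits]\label{LemmaOrbit} Let $A$ be a non-trivial irreducible representation of a complex simple Lie algebra $\mathfrak{s}$, with highest weight vector $\omega$. If $A$ is not standard, then $\dim (\mathfrak{s}\,\omega)\ll(\dim A)^{1/2}$, with an absolute implicit constant.
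\end{lemma}
\begin{proof} We may assume that $\mathfrak{s}$ is classical of large rank $\rho$. Let $\lambda$ be the highest weight. By Weyl's formula, $\dim A$ increases with the coefficients of $\lambda$ on the fundamental weights $\varpi_i$. Call $\varpi_1,\varpi_2,\varpi_3$ and their duals \emph{small}.

The other fundamental representations have dimension $\gg\rho^4$. If one of their weights occurs in $\lambda$ we are done, as $\dim\mathfrak{s}\ll\rho^2$.

Suppose that only small weights occur. Then all but $O(\rho)$ roots are orthogonal to $\lambda$, so $\dim(\mathfrak{s}\,\omega)\ll\rho$. As $A$ is not standard, $\lambda-\mu$ is dominant for some $\mu$ among $2\varpi_1,\varpi_2,\varpi_3$, their duals, and (in type A) $\varpi_1+\varpi_\rho$. Each of these gives a representation of dimension $\gg\rho^2$.
\end{proof}

\begin{proposition}[Monodromy and Hodge classes]\label{PropMono} Suppose that $\codim V\le 2d^m$. Then the local system of primitive rational cohomology on $V^\circ(\C)$ is an orthogonal direct sum $H_0\oplus H_1$, where $H_0$ has type $(m,m)$ at every point, and $\gfrak_V=\so(H_1)$.
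\end{proposition}
\begin{proof} We work at an arbitrary point $f\in V^\circ(\C)$, and we use the same letter for a rational subspace and its complexification.

\emph{The decomposition.} By Lemma \ref{LemmaFixed} we can write $\xi=\xi_0+\xi'$, where $\xi_0\in\gfrak$ and $\xi'$ commutes with $\gfrak$. The element $\xi_0$ is semisimple because its adjoint action is, and so $\xi'$ is semisimple too. Hence $H$ is a direct sum of irreducible $\gfrak$-modules on each of which $\xi'$ is a scalar. These summands are graded and stable under $T$. Let $H_1$ be one of them that meets $R_{a_0}$ non-trivially. By Lemma \ref{LemmaSplit} it has codimension $O(d^{m+1/2})$ in $H$.

Then $H_0=H_1^\perp$ is a graded $\gfrak$-submodule of dimension $O(d^{m+1/2})$. It is smaller than the irreducible module $H_1$, so $H=H_0\oplus H_1$.

A non-zero $\omega\in R_{a_q}$ with $q<m$ has $\dim (T\omega)\gg d^{m+1}$ by Lemma \ref{LemmaRank}, so it cannot lie in $H_0$. The cup product is non-degenerate on $H_0$, so $H_0$ has no component with $q>m$ either. Thus $H_0$ has type $(m,m)$.

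Now $H_1$ is the only irreducible $\gfrak$-submodule of dimension greater than $h/2$. So it is defined over $\Q$ and preserved by parallel transport, and the same is true of $H_0$. The cup product is definite on the rational points of $H_0$, and the monodromy preserves a lattice there. Hence $\gfrak$ kills $H_0$ and acts faithfully on $H_1$.

\emph{A large standard factor.} Choose a Cartan subalgebra containing $\xi_0$ and positive roots for which $\xi_0$ is dominant. A highest weight vector $\omega$ of $H_1$ then lies in $R_{a_0}$. Lemma \ref{LemmaRank} gives
$$
\dim (\gfrak\,\omega)\ge \dim (T\omega)\gg d^n.
$$
Let $\gfrak_1,\dots,\gfrak_s$ be the simple factors of $\gfrak$. Write $H_1=A_1\otimes\dots\otimes A_s$ and $\omega=\omega_1\otimes\dots\otimes\omega_s$ accordingly, with $\dim A_1$ maximal. We have $s\le\log_2 h$, and $\dim A_i\le h^{1/2}\ll d^{(n+1)/2}$ for $i\ge 2$. Since $(n+1)/2<n$, the inequality $\dim(\gfrak\,\omega)\le\sum_i\dim(\gfrak_i\omega_i)$ gives
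$$
\dim A_1\ge \dim(\gfrak_1\omega_1)\gg d^n.
$$
As $\dim A_1\ll d^{n+1}$, Lemma \ref{LemmaOrbit} shows that $A_1$ is standard.

\emph{There are no other factors.} Suppose that $s\ge 2$. Put $A'=A_2\otimes\dots\otimes A_s$ and $\omega'=\omega_2\otimes\dots\otimes\omega_s$, so that $\dim A'\ll d$. Write $A'=\C\omega'\oplus A''$, where $A''\ne 0$ is the sum of the other weight spaces.

For $g\in T$, let $\theta'(g)$ be the component of $\theta(g)$ in $\gfrak_2\oplus\dots\oplus\gfrak_s$. We have $[\xi_0,\theta'(g)]=-\theta'(g)$. So $\theta'(g)$ is a sum of negative root vectors, and it maps $A'$ into $A''$. The subspace
$$
T'=\{g\in T:\theta'(g)\omega'=0\}
$$
has codimension at most $2d^m+O(d)\le d^{m+1/2}$ in $S_d$, and it preserves both terms of the graded decomposition
$$
H=(A_1\otimes\omega')\oplus\big((A_1\otimes A'')\oplus H_0\big).
$$
The first term contains $\omega$, and the second has dimension $\gg d^n$. This contradicts Lemma \ref{LemmaSplit}.

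So $H_1$ is a standard representation of $\gfrak$. In each of the three classical types this gives $\dim\gfrak\ge\dim\so(H_1)$. Since $\gfrak\subseteq\so(H_1)$, we have equality.
\end{proof}

To interpret $H_0$ we use the following case of the main theorem of \cite{Otw}. See also \cite[Th\'eor\`eme 1]{OtwHodge} for a stronger statement.

\begin{theorem}[Otwinowska]\label{ThmOtw} Let $d$ be large in terms of $m$, and let $\lambda$ be a non-zero primitive Hodge class on a smooth hypersurface $X_f\subseteq\Pro^{2m+1}_\C$ of degree $d$. Suppose that the germ at $f$ of the locus where $\lambda$ remains a Hodge class has codimension at most $2d^m/m!$. Then $X_f$ contains a subvariety of dimension $m$ and degree at most $2$.
\end{theorem}

For an $m$-plane $P$, let $V_P\subseteq\A^M$ be the linear space of forms vanishing on $P$. It has codimension $r$. It meets $U$, because the Fermat hypersurface contains an $m$-plane and all $m$-planes are projectively equivalent. Let $\Lambda$ be the union of all the $V_P$, which is Zariski closed.

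\begin{corollary}\label{CoroMono} The following hold for $d$ large in terms of $n$.
\begin{itemize}
\item[(i)] If $\codim V\le r+1$ and $\dim\Gamma_V<\binom{h}{2}$, then $V\subseteq\Lambda$.
\item[(ii)] For every $m$-plane $P$ we have $\dim\Gamma_{V_P}\ge\binom{h-1}{2}$.
\end{itemize}
\end{corollary}
\begin{proof} We have $r+1\le 2d^m/m!$, so Proposition \ref{PropMono} applies in both cases.

Let us prove (i). By \eqref{EqDim} we have $H_0\ne 0$. By Theorem \ref{ThmOtw}, each member of $V^\circ$ contains an $m$-plane or an $m$-dimensional quadric. Such quadrics depend on $O(1)$ parameters, and each one imposes $r+\binom{d+m-1}{m}\ge r+d$ conditions. So the forms vanishing on some quadric have codimension greater than $r+1$. As $V$ is irreducible, $V\subseteq\Lambda$.

For (ii), we must show that $\dim H_0\le 1$. Let $\mathfrak{p}=(y_0,\dots,y_m)$ be the ideal of $P$, and take a smooth form $f=\sum y_ig_i$. The space $H_0\subseteq R_{a_m}$ is stable under $T=\mathfrak{p}_d$, so it is killed by $T$. Since $a_m=(m+1)(d-2)\ge d$, it is orthogonal to $\mathfrak{p}_{a_m}$ under Macaulay's pairing. Hence $\dim H_0\le\dim (R/\mathfrak{p}R)_{a_m}$.

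The ring $R/\mathfrak{p}R=S/(y_0,\dots,y_m,g_0,\dots,g_m)$ is an Artinian complete intersection of top degree $(m+1)(d-2)=a_m$. So this last dimension is $1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Hypersurfaces containing a linear space}\label{SecPlanes}

In this section we count the integral points of $\Lambda$. We keep assuming that $d$ is large in terms of $n$, but from now on implicit constants may depend on $d$. We put $\nu=M-r$.

An $m$-plane $P$ defined over $\Q$ corresponds to a primitive lattice $P_\Z\subseteq\Z^N$ of rank $m+1$. Let $\Ht(P)$ be the largest absolute value of a Pl\"ucker coordinate of $P_\Z$. Let $L_P=V_P\cap\Z^M$, a lattice of rank $\nu$. Using the Euclidean volume on $V_P(\R)$, define
\begin{equation}\label{EqGamma}
\gamma_P=\frac{\mathrm{vol}\left(V_P(\R)\cap[-1,1]^M\right)}{\det L_P}\quad\mbox{ and }\quad \gamma=\sum_P\gamma_P,
\end{equation}
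where $P$ runs over the $m$-planes defined over $\Q$. We will prove:

\begin{proposition}\label{PropPlanes} The series $\gamma$ converges. The number of smooth forms $f\in\Lambda\cap\Z^M$ with $\|f\|\le B$ is $\gamma B^\nu+O(B^{\nu-1})$. All but $O(B^{\nu-1})$ of them vanish on exactly one $m$-plane $P$, which is defined over $\Q$ and has $\Ht(P)\le B$.
\end{proposition}

Planes of small height are handled by the geometry of numbers. Let $\kappa=\binom{d+m}{m+1}$.

\begin{lemma}[Planes of small height]\label{LemmaSmall} We have $\gamma_P\asymp \Ht(P)^{-\kappa}$. If $\Ht(P)\le B$, then:
\begin{itemize}
\item[(i)] The number of $f\in L_P$ with $\|f\|\le B$ is $\gamma_PB^\nu+O(B^{\nu-1}\Ht(P)^{1-\kappa})$.
\item[(ii)] At most $O_D(B^{\nu-1}\Ht(P)^{1-\kappa})$ of them lie on a given proper subvariety of $V_P$ of degree at most $D$.
\end{itemize}
\end{lemma}
\begin{proof} Restriction to $P$ identifies $\Z^M/L_P$ with $\Sym^d(P_\Z^\vee)$. To estimate covolumes up to bounded factors, we may use an inner product on forms that is invariant under the orthogonal group of $\R^N$. Then the quotient metric does not depend on $P$ when it is written in orthonormal coordinates on $P_\Z\otimes\R$. Since $\det\Sym^d(A)=(\det A)^\kappa$ for $A\in\GL_{m+1}$, the quotient lattice has covolume $\asymp(\det P_\Z)^{-\kappa}$. So $\det L_P\asymp \Ht(P)^\kappa$, which gives the first assertion.

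The ideal of $P$ is generated by linear forms whose non-zero coefficients are Pl\"ucker coordinates, up to sign. So the successive minima of $L_P$ are $O(\Ht(P))$. Take a reduced basis $b_1,\dots,b_\nu$ of $L_P$. Then $\|b_i\|\ll\Ht(P)$ and $\prod_i\|b_i\|\asymp\det L_P$, and any $f=\sum t_ib_i$ has $|t_i|\ll\|f\|/\|b_i\|$.

The fundamental parallelepiped has diameter $O(\Ht(P))$. Comparing volumes, the count in (i) is $\gamma_PB^\nu(1+O(\Ht(P)/B))$.

For (ii), the vectors $(t_i)$ lie in a box with $O(B^\nu/\det L_P)$ integral points, all of whose sides have length $\gg B/\Ht(P)$. A non-zero polynomial of degree at most $D$ vanishes on a proportion $O_D(\Ht(P)/B)$ of these points.
\end{proof}

For planes of large height we use Ekedahl's sieve \cite{Ekedahl}, in the quantitative form of \cite[Theorem 3.3]{BhargavaSieve}.

\begin{theorem}[The geometric sieve]\label{ThmSieve} Let $Z\subseteq\A^\nu_\Z$ be a closed subscheme of codimension at least $c\ge 2$, and let $2\le Q\le B$. The number of $g\in\Z^\nu$ with $\|g\|\le B$ that reduce into $Z$ modulo some prime $p>Q$ is $O_Z(B^\nu Q^{1-c})$.
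\end{theorem}

\begin{lemma}[Planes of large height]\label{LemmaLarge} The number of $f\in\Z^M$ with $\|f\|\le B$ that vanish on some $m$-plane $P$ defined over $\Q$ with $\Ht(P)>B$ is $O(B^{\nu-1})$.
\end{lemma}
\begin{proof} Put $Q=B^{1/(m+1)}$, so that $Q^2\le B$. We may assume $Q\ge 2$. Split the $N=2m+2$ variables into two groups $y$ and $z$ of size $m+1$. There are finitely many ways to do this, so it suffices to treat the planes for which the projection $z:P_\Z\to\Z^{m+1}$ has determinant $\pm\Ht(P)$.

Write $f=g+u$ with $u=f(0,z)$. Then $u$ has $r$ coefficients, while $g$ lies in the ideal $(y)$ and has $\nu$ coefficients. We first count the possible $g$.

By the Smith normal form, there are a basis $e_0,\dots,e_m$ of $P_\Z$ and an integer $q_0\ge\Ht(P)^{1/(m+1)}>Q$ with $z(e_0)\equiv 0\bmod q_0$. Let $q$ divide $q_0$. We have $f(te_0+e_1)=0$ identically in $t$, and $u(te_0+e_1)$ is constant modulo $q$. Therefore
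\begin{equation}\label{EqConst}
g(te_0+e_1)\mbox{ is a constant polynomial in }(\Z/q)[t].
\end{equation}

For given $e_0$ and $e_1$ modulo $q$, this is a system of $d$ independent linear conditions on $g$. Indeed, modulo $q$ there are a linear form $\alpha$ in $y$ with $\alpha(e_0)=1$, and a linear form $\beta$ with $\beta(e_0)=0$ and $\beta(e_1)=1$. The forms $\alpha^j\beta^{d-j}\in (y)$ restrict to $(t+\alpha(e_1))^j$ for $1\le j\le d$. So the map sending $g$ to the coefficients of $t,\dots,t^d$ is onto $(\Z/q)^d$. Letting $e_0$ and $e_1$ vary, we see that $g$ lies in a set of at most $q^{\nu-c}$ classes modulo $q$, where $c=d-2N$, and this set depends only on $q$.

There are now two cases.
\begin{itemize}
\item Suppose that all prime factors of $q_0$ are at most $Q$. Then $q_0$ has a divisor $q$ with $Q<q\le Q^2\le B$. The number of such $g$ is $\ll\sum_{q>Q}B^\nu q^{-c}\ll B^\nu Q^{1-c}$.

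\item Suppose that $q_0$ has a prime factor $p>Q$. Consider the $\Z$-scheme of triples $(e_0,e_1,g)$ with $z(e_0)=0$, with $e_0$ and $e_1$ linearly independent, and with $g(te_0+e_1)$ constant. By the computation above, it is a vector bundle of rank $\nu-d$ over an open subscheme of an affine space of relative dimension at most $2N$. So the closure $Z$ of its image in $\A^\nu_\Z$ has codimension at least $c$. By \eqref{EqConst}, $g$ reduces into $Z$ modulo $p$. Theorem \ref{ThmSieve} gives $O(B^\nu Q^{1-c})$ possibilities again.
\end{itemize}

Finally, fix $g$. The plane $P$ is a graph $y=Az$ for a square matrix $A$, and $u(z)=-g(Az,z)$. So $u$ lies on a variety of dimension at most $(m+1)^2$ and of bounded degree, determined by $g$. This leaves $O(B^{(m+1)^2})$ choices for $u$. The total number of $f$ is
$$
\ll B^{\nu+(m+1)^2-(d-2N-1)/(m+1)},
$$
and the exponent is at most $\nu-1$ when $d$ is large.
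\end{proof}

\begin{proof}[Proof of Proposition \ref{PropPlanes}] There are $O(B^K)$ rational $m$-planes of height at most $B$, where $K=\binom{N}{m+1}$. Since $\kappa\ge d$ is large, the series $\sum_P\Ht(P)^{1-\kappa}$ converges. Hence $\gamma$ converges, and $\sum_{\Ht(P)>B}\gamma_P\ll 1/B$.

Let $\Lambda_2$ be the closure of the set of forms vanishing on two different $m$-planes $P$ and $P'$. Take a linear form that vanishes on $P$ but not on $P'$. Its multiples show that $V_P\cap V_{P'}$ has codimension at least $r+d$. So $\codim\Lambda_2\ge r+d-2(m+1)^2>r$. Thus $\Lambda_2$ has $O(B^{\nu-1})$ integral points of size at most $B$, and it contains no $V_P$.

An integral form in $\Lambda-\Lambda_2$ vanishes on a unique $m$-plane, which is therefore defined over $\Q$. By Lemma \ref{LemmaLarge}, the number that we want is
$$
\sum_{\Ht(P)\le B}\#\{f\in (L_P\cap U)-\Lambda_2 : \|f\|\le B\}+O(B^{\nu-1}).
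$$
The forms of $V_P$ that are singular or lie in $\Lambda_2$ make up a proper closed subset, whose degree is bounded independently of $P$. By Lemma \ref{LemmaSmall}, each term of the sum is $\gamma_PB^\nu+O(B^{\nu-1}\Ht(P)^{1-\kappa})$. Summing over $P$ finishes the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Counting the exceptions}\label{SecProofs}

We now prove the two theorems of the introduction. We take $d_0(n)$ large enough for the results of Sections \ref{SecMono} and \ref{SecPlanes}. This choice does not depend on $\ell$.

\begin{lemma}\label{LemmaClass} If $f\in U(\Q)$ and $X_f$ contains an $m$-plane $P$, then $X_f$ has a primitive algebraic class $\lambda_P$ with $\lambda_P^2\ne 0$. If $X_f$ has any non-zero primitive Tate class, then $G_f$ is not open.
\end{lemma}
\begin{proof} Let $\eta$ be the hyperplane class and put $\lambda_P=d[P]-\eta^m$. This class is primitive. It is non-zero, as otherwise the integer $[P]^2$ would equal $1/d$. Then $\lambda_P^2\ne 0$ by the Hodge--Riemann relations. The last assertion holds because an open subgroup of $\Orth(\Hcal_f)$ fixes no non-zero vector.
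\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}] Apply Corollary \ref{CoroCover} with $\epsilon=1$ and $e=\binom{h}{2}=\dim \Orth(\Hcal_f)$. Let $k$ be the integer that it provides, and put $I_0=\ell^{kh^2}+1$.

Let $f$ be counted by $E(I_0,B)$. By Lemma \ref{LemmaDelta}(ii) we have $\delta_k(G_f)<e$. So $f$ lies on one of $O(B)$ subvarieties $V$ of bounded degree with $\dim\Gamma_V<e$. Those of codimension at least $r+2$ contain
$$
O(B\cdot B^{M-r-2})=O(B^{M-r-1})
$$
integral points of size at most $B$ in total. The others are contained in $\Lambda$, by Corollary \ref{CoroMono}(i).

Conversely, by Lemma \ref{LemmaClass} every smooth form $f\in\Lambda\cap\Z^M$ with $\|f\|\le B$ is counted by $E(\infty,B)$. So for $I_0\le I\le\infty$, the forms counted by $E(I,B)$ are those of Proposition \ref{PropPlanes} together with $O(B^{M-r-1})$ others. The theorem follows from that proposition.
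\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTate}] \emph{Proof of (i).} By Lemma \ref{LemmaClass}, the number in question lies between the count of Proposition \ref{PropPlanes} and $E(\infty,B)$.

\emph{Proof of (ii).} The space $H^n(X_{f,\Qbar},\Q_\ell(m))$ is the direct sum of $\Q_\ell\eta^m$ and the primitive part. If $G_f$ is open, then the primitive part is irreducible and has no non-zero Tate class, so there is nothing to prove.

By the previous proof and Proposition \ref{PropPlanes}, all but $O(B^{M-r-1})$ of the remaining forms lie in $L_P$ for some rational $m$-plane $P$ with $\Ht(P)\le B$. For such $f$, the group $G_f$ is contained in the stabilizer of $\lambda_P$, which has dimension $e'=\binom{h-1}{2}$.

By Corollary \ref{CoroMono}(ii), Proposition \ref{PropStep} applies to $V_P$ with $D=1$ and $e=e'$. So the forms in $L_P$ with $\|f\|\le B$ and $\dim G_f<e'$ lie on $O(B^\epsilon)$ proper subvarieties of $V_P$ of bounded degree, uniformly in $P$. By Lemma \ref{LemmaSmall}(ii), their total number over all $P$ is
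$$
\ll_\epsilon B^{M-r-1+\epsilon}\sum_P\Ht(P)^{1-\kappa}\ll_\epsilon B^{M-r-1+\epsilon}.
$$

For every other $f$, the group $G_f$ is open in the stabilizer of $\lambda_P$. The primitive part is then the direct sum of $\Q_\ell\lambda_P$ and an irreducible representation with no non-zero Tate class. So the representation is semisimple, and its Tate classes are spanned by $\eta^m$ and $[P]$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
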